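\documentclass[amsmath,amssymb]{revtex4}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\hh}{\mathfrak h}
\newcommand{\hd}{\mathfrak d}
\newcommand{\hf}{\mathfrak f}
\newcommand{\hg}{\mathfrak g}
\newcommand{\hk}{\mathfrak k}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\fin}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Asymptotic completeness and Levinson's theorem for a Fermi gas,
strong interactions included}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider a Fermi gas with a localized, number conserving interaction
of arbitrary strength. We prove that it is asymptotically complete at all
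positive temperatures, in and out of equilibrium, if and only if it has no
bound state, and that this holds for an open and dense set of interactions.
The bound states define classes in a $K$-group of integer polynomials, and an
exact Levinson theorem expresses the total time delay through these classes.
\end{abstract}

\maketitle

\section{Introduction}

Asymptotic completeness is the statement that a system consists of its
scattering part and of its bound states, and of nothing else. It is the
basis of Levinson's theorem, which Kellendonk and Richard recognized as the
computation of the index of a wave operator \cite{KR}. For one particle this
point of view is now well developed (see \cite{R,ACLR}). An impurity in a
metal, however, scatters infinitely many particles, and these interact. The
wave operators are then replaced by M{\o}ller morphisms \cite{Rob}, which are
easy to construct but need not be invertible \cite{Maa}. For interacting
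Fermi gases completeness has been obtained by summing the Dyson series, and
therefore only at weak coupling \cite{BM,FMU,JOP,CMP,MB}.

Here we remove the restriction on the coupling. For number conserving
interactions which satisfy a condition of Enss type \cite{Enss}, the only
obstruction to completeness is a finite dimensional algebra of conserved
observables. This algebra is generically trivial. It is detected by an
identity of Levinson type, of the kind which \cite{KR} expected from richer
$K$-groups. No expansion is used. The proof lets a dilute portion of the
incoming gas empty the scatterer, which erases its memory. The closest earlier
idea belongs to the scattering theory of quantum Markov chains \cite{KM}: Gohm,
Haag and K\"ummerer deduce completeness from the possibility of preparing a
pure state in both directions of time \cite{GHK}. Our systems are not
Markovian, and the preparation is derived from ergodicity.

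Section \ref{frame} recalls the framework and Section \ref{results} states the
results. Sections \ref{chan} to \ref{delay} contain the general proofs. In
Section \ref{ex} we treat quantum dots, repulsive interactions and generic
interactions.

\section{Scattering at positive density}\label{frame}

The one-particle space is $\hh=\hd\oplus\hh_0$. Here $\hd=\C^n$, $n\geq0$,
describes the levels of a dot, and $\hh_0=L^2(\R;\hk)$ with $\hk$ separable.
The free evolution $f_t=e^{ith}f$ is trivial on $\hd$ and is given by
$f_t(s)=f(s-t)$ on $\hh_0$. Thus $s$ is the time at which a particle reaches
the scatterer, and the Fourier transform $\hat f(\lambda)$ is the energy
representation. We call $f\in\hh$ \emph{regular} if
\begin{equation*}
\|f\|_*:=\|f\|+\int_0^\infty\|1_{|s|>r}f\|\,\d r<\infty ,
\end{equation*}
where cut-offs in $s$ are understood to vanish on $\hd$.

Every absolutely continuous Hamiltonian is the restriction of such an $h$ to an
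invariant subspace. The added modes are spectators which never interact.
Schwartz functions are regular for leads with linear dispersion and for the
massless Dirac operator on $\R^3$. For $-\Delta$ on $\R^d$, take a Schwartz
function which vanishes to order $m\geq0$ at zero momentum. Its energy
representation begins with $\lambda^{(d+2m-2)/4}$, so that
$\|1_{|s|>r}f\|=O(r^{-(d+2m)/4})$. It is regular if $d+2m>4$.

Let $\A(\hg)$ be the CAR algebra of a closed subspace $\hg\subset\hh$. We put
$\A=\A(\hh)$ and $\A_0=\A(\hh_0)$, and denote by $\G\subset\A$ the subalgebra
fixed by the gauge transformations $a(f)\mapsto e^{i\theta}a(f)$. The
interaction is any self-adjoint element of the form
\begin{equation}\label{V}
V=\sum_j c_j\,a^*(f_{j,1})\cdots a^*(f_{j,k})\,a(f_{j,k+1})\cdots a(f_{j,2k}),
\qquad k=k(j)\leq k_0,\quad \|f_{j,i}\|_*\leq1,\quad \sum_j|c_j|<\infty .
\end{equation}
Nothing is assumed about the size of $\sum|c_j|$. The free dynamics is
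$\alpha^0_t(a(f))=a(f_t)$. The interacting one is
$\alpha_t(A)=\Gamma_t\alpha_t^0(A)\Gamma_t^*$, where
$\dot\Gamma_t=i\Gamma_tV_t$, $\Gamma_0=1$ and $V_t=\alpha^0_t(V)$. As we recall
in Section \ref{chan}, the M{\o}ller morphisms
\begin{equation*}
\gamma_\pm:\A_0\to\A,\qquad
\gamma_\pm(Y)=\lim_{t\to\pm\infty}\alpha_t\alpha^0_{-t}(Y),
\end{equation*}
exist in norm. They commute with gauge transformations and satisfy
$\alpha_t\gamma_\pm=\gamma_\pm\alpha^0_t$.

Let $\sigma$ be an $\alpha^0$-invariant state on $\A_0$, with GNS
representation $(\mathcal H_\sigma,\pi_\sigma,\xi)$ and
$\M_\sigma=\pi_\sigma(\A_0)''$. We call $\sigma$ \emph{mixing} if
$\alpha^0_t(X)\to\langle\xi,X\xi\rangle$ weakly as $|t|\to\infty$, for all
$X\in\M_\sigma$. The support of the state in $\M_\sigma$ is invariant, hence
equal to $1$, so $\xi$ is separating. A gauge invariant quasi-free state is
mixing if its density commutes with $h$ and has neither $0$ nor $1$ as an
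eigenvalue (see \cite{AJPP}). This covers several reservoirs with different
positive temperatures and chemical potentials.

The quasi-free state $\omega_\rho$ on $\A$ with constant density
$\rho\in(0,1)$ plays a special role. It satisfies
$\omega_\rho(AB)=\omega_\rho(BA)$ for $A\in\G$ and $B\in\A$, so it is invariant
under both dynamics. We write $\kappa=\rho(1-\rho)$ and
$(A|B)=\omega_\rho(A^*B)-\omega_\rho(A^*)\omega_\rho(B)$.

To define the time delay, choose an orthonormal basis $(e_{0,k})_{k\geq1}$ of
$L^2([0,1];\hk)$. Let $e_{l,k}$ be the translate by $l\in\Z$, and
$N_{l,k}=a^*(e_{l,k})a(e_{l,k})$. We set
\begin{equation}\label{w}
c(m)=\frac1\kappa\sum_k\sum_{k'}\big(\gamma_+N_{m,k'}\big|\gamma_-N_{0,k}\big),
\qquad
w(\rho)=\lim_{r\uparrow1}\sum_{m\neq0}m\,r^{|m|}c(m).
\end{equation}
Each term of $c(m)$ is the change in the occupation of an outgoing mode when an
incoming mode, $m$ time units earlier, is filled rather than empty. So
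$w(\rho)$ is the total time delay. If $V$ is quadratic the terms are
$|\langle e_{m,k'},Se_{0,k}\rangle|^2$, with $S$ the one-particle scattering
operator, and for smooth $S$ one finds the winding number
$w=\frac1{2\pi i}\int\mathrm{tr}[S^*(\lambda)S'(\lambda)]\,\d\lambda$.

\section{Completeness and its topological test}\label{results}

The bound states are described by the algebra of conserved observables
\begin{equation*}
\B=\{B\in\G\ :\ \alpha_t(B)=B\ \hbox{ for all }t\}.
\end{equation*}
We say that there is \emph{no bound state} if $\B=\C$. We shall see that $\B$
is finite dimensional and commutes with $\gamma_\pm(\A_0)$. Write $1=\sum q$ as
a sum of minimal projections of $\B$, which we call \emph{channels}. This
decomposition is unique up to a unitary of $\B$. The function
\begin{equation*}
p_q(\rho)=\omega_\rho(q)
\end{equation*}
is a polynomial with integer coefficients. It is the class of $q$ in
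$K_0(\G)\cong\Z[\rho]$, see \cite{Ren}. A channel is called \emph{simple} if
the lowest non-zero coefficient of $p_q$ is $1$. In Fock space this means that
the state with the fewest particles in the range of $q$ is unique. If there is
no bound state, the only channel is $q=1$, and it is simple.

\begin{theorem}\label{AC}
Let $q$ be a simple channel and $\sigma$ a mixing state. There is exactly one
state $\omega$ on $\A$ with $\omega(q)=1$ and $\omega\circ\gamma_-=\sigma$. It
is $\alpha$-invariant, and the associated GNS representation $\pi$ of $q\A q$
satisfies
\begin{equation}\label{complete}
\pi\big(q\gamma_-(\A_0)\big)''=\pi(q\A q)''=\pi\big(q\gamma_+(\A_0)\big)''.
\end{equation}
\end{theorem}

The interacting $W^*$-dynamical system in the channel $q$ is therefore
isomorphic to the free one. The two Liouvilleans are unitarily equivalent, and
the scattering operator from $\mathcal H_\sigma$ to
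$\mathcal H_{\omega\circ\gamma_+}$ is unitary. For $q=1$ the state $\omega$ is
the physical equilibrium or steady state. Indeed, if the restriction of a state
$\varphi$ to $\A_0$ is $\sigma$-normal, every limit point $\psi$ of
$\varphi\circ\alpha_t$ as $t\to+\infty$ satisfies $\psi\circ\gamma_-=\sigma$, and
so equals $\omega$.

The next result holds for all interactions, whether the channels are simple or
not.

\begin{theorem}\label{Lev}
For every $\rho\in(0,1)$ the iterated sums and the limit in \eqref{w} exist, and
\begin{equation}\label{levinson}
w(\rho)=n-\rho(1-\rho)\sum_q\frac{p_q'(\rho)^2}{p_q(\rho)}\ .
\end{equation}
\end{theorem}

This is Levinson's theorem for the interacting gas. The left hand side is made
of scattering data. The right hand side depends only on $n$ and on classes in
$K_0(\G)$, and the sum is the Fisher information of the probabilities
$p_q(\rho)$. If $V$ is quadratic with $N_b$ one-particle bound states, the
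channels are their $2^{N_b}$ occupation patterns. They are simple, with
$p_q=\rho^k(1-\rho)^{N_b-k}$, and \eqref{levinson} gives the usual
$w=n-N_b$. With interactions, $w$ is a rational function of the density.
Rational functions also classify number conserving quantum cellular automata,
where they are measured by a charge flow analogous to \eqref{w} \cite{ZL}.

We call the gas \emph{asymptotically complete} if the conclusion of Theorem
\ref{AC} holds with $q=1$ for every mixing state. The two theorems give
\begin{equation}\label{equiv}
\hbox{asymptotic completeness}\iff\B=\C\iff w(\rho)=n\ \hbox{ for all }\rho .
\end{equation}
Indeed, suppose that there are several channels. By \eqref{oq} below, each of
them carries a state $\omega$ with $\omega\circ\gamma_-=\omega_\rho$, so
uniqueness fails. Moreover the non-negative integers $p_q(0)$ add up to $1$.
One of them vanishes, the corresponding $p_q$ is not constant, and
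$w\not\equiv n$.

Finally, \eqref{equiv} is the typical situation. Fix $k_0\geq2$ and let
$\Sigma$ be $[0,\infty)$ or $\R$. Let $\mathcal V$ be the space of
interactions \eqref{V} with all $\hat f_{j,i}$ supported in $\Sigma$, normed by
the infimum of $\sum|c_j|$.

\begin{theorem}\label{gen}
If $\dim\hk=\infty$, as for a gas in $\R^d$ with $d\geq2$, the asymptotically
complete interactions form an open and dense subset of $\mathcal V$.
\end{theorem}

\section{Constructing the channels}\label{chan}

Let $\M_\rho$ be the weak closure of $\A$ in the representation defined by
$\omega_\rho$. We use the conditional expectations $E^\rho_\hg:\A\to\A(\hg)$
given by $E_\hg^\rho(XY)=X\omega_\rho(Y)$ for $X\in\A(\hg)$ and
$Y\in\A(\hg^\perp)$, see \cite{AM}. They preserve $\omega_\rho$, commute with
gauge transformations and extend normally to $\M_\rho$. One has
$E^\rho_\hg E^\rho_{\hg'}=E^\rho_{\hg\cap\hg'}$ if the projections onto $\hg$
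and $\hg'$ commute. The map $E_\hg:=E_\hg^{1/2}$ is the average over all sign
changes of the Majorana generators of $\A(\hg^\perp)$. Hence an even element
which commutes with $\A(\hg^\perp)$ belongs to $\A(\hg)$, and
\begin{equation}\label{PP}
X\leq4^{\dim\hf}E_\hg(X)\qquad\hbox{for }0\leq X\in\A(\hf\oplus\hg).
\end{equation}

For a projection $P$ on $\hh$ put
$\eta_P(t)=\sum_j|c_j|\sum_i\|P(f_{j,i})_t\|$. By regularity, $\eta_P$ is
integrable on $\R_-$ if $P\leq1_{s>-R}$, and on $\R_+$ if $P\leq1_{s<R}$.

\begin{lemma}\label{split}
The morphisms $\gamma_\pm$ exist. For every $\eps>0$ there are a decomposition
$\hh=\hg_+\oplus\hf\oplus\hg_-$, with $\hg_\pm\subset L^2(\R_\mp;\hk)$ and
$\dim\hf<\infty$, and unitaries $u_\pm\in\G$ with $\|u_\pm-1\|\leq\eps$, such that
\begin{align}
\gamma_\pm(Y)&=u_\pm Yu_\pm^*&&\hbox{for }Y\in\A(\hg_\pm),\label{inner}\\
\lim_{t\to\pm\infty}\mathrm{dist}\big(u_\pm^*\alpha_t(A)u_\pm,\A(\hg_\pm^\perp)\big)
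&=0&&\hbox{for }A\in\A.\label{escape}
\end{align}
\end{lemma}

\noindent\emph{Proof.} We treat the sign $+$. Let $P\leq1_{s<R}$ have range
$\hg$, and define $\Gamma'_t$ like $\Gamma_t$ with $V_t$ replaced by
$E_{\hg^\perp}(V_t)$. Then $\Gamma'_t\in\G\cap\A(\hg^\perp)$ commutes with
$\A(\hg)$. Replacing each form factor $f$ of $V_t$ by $(1-P)f$ shows that
$\mathrm{dist}(V_t,\A(\hg^\perp))\leq\eta_P(t)$. The derivative of
$u_t=\Gamma_t\Gamma_t'^*$ thus has norm at most $2\eta_P(t)$. So $u_t$ converges
to a unitary $u$ with $\|u-1\|\leq2\int_0^\infty\eta_P$. For $Y\in\A(\hg)$ we
have $\alpha_t\alpha^0_{-t}(Y)=u_tYu_t^*\to uYu^*$. As $R$ is arbitrary,
$\gamma_+$ exists.

Now take $P=1_{s<0}-F$, where the finite rank projection $F$ increases to
$1_{s<0}$. By dominated convergence $2\int_0^\infty\eta_P\leq\eps$ for large
$F$. This defines $\hg_+$ and $u_+$. If $A\in\A(\hd\oplus L^2([-R,\infty);\hk))$
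and $t>R$, then $u_t^*\alpha_t(A)u_t=\Gamma_t'\alpha^0_t(A)\Gamma_t'^*$ lies in
$\A(\hg_+^\perp)$. Such $A$ are dense, which gives \eqref{escape}.\fin

\begin{lemma}\label{bound}
The elements $B\in\M_\rho$ with $\alpha_1(B)=B$ form a finite dimensional
subalgebra of $\A$. For each decomposition as in Lemma \ref{split} they satisfy
$\|B-E^\rho_\hf B\|\leq8\eps\|B\|$.
\end{lemma}

\noindent\emph{Proof.} The norm $\|X\|_2=\omega_\rho(X^*X)^{1/2}$ is preserved
by $\alpha_t$ and by conjugation with $u_\pm$, and
$E_\pm:=E^\rho_{\hg_\pm^\perp}$ is an orthogonal projection for it. For $A\in\A$
and $m\in\Z$,
\begin{equation*}
\|(1-E_\pm)(u_\pm^*Bu_\pm)\|_2\leq\|B-A\|_2+\|(1-E_\pm)(u_\pm^*\alpha_m(A)u_\pm)\|_2 .
\end{equation*}
Let $m\to\pm\infty$ and then $A\to B$. By \eqref{escape}, $u_\pm^*Bu_\pm$ is
fixed by $E_\pm$. Hence $\|B-E_\pm B\|\leq4\eps\|B\|$ in operator norm, and the
estimate follows from $E_+E_-=E^\rho_\hf$. Since $\eps$ is arbitrary, $B\in\A$.
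For $8\eps<1$ the map $B\mapsto E^\rho_\hf B$ is injective, so the dimension is
finite.\fin

In particular $\B$ is finite dimensional. It commutes with $\gamma_\pm(\A_0)$,
because $[B,\alpha_t\alpha^0_{-t}Y]=\alpha_t([B,\alpha^0_{-t}Y])\to0$ for
$B\in\B$.

Let $q\in\B$ be a projection and $\eps<1/32$. By Lemma \ref{bound} the spectral
projection $q'$ of $E_\hf q$ for $[\frac12,1]$ satisfies $\|q-q'\|\leq16\eps$. Hence
\begin{equation}\label{qq}
q=vq'v^*,\qquad q'\in\G\cap\A(\hf),\qquad v\in\G\hbox{ unitary},\qquad
\|v-1\|\leq32\eps .
\end{equation}
If $q'_k$ denotes the $k$-particle part of $q'$ in the Fock space of $\hf$, then
$p_q(\rho)=\sum_k\mathrm{rank}(q'_k)\rho^k(1-\rho)^{\dim\hf-k}$. So $p_q\in\Z[\rho]$,
and a channel is simple exactly when the first non-zero $q'_k$ has rank one.

The state $\omega_\rho^q(A):=\omega_\rho(qAq)/\omega_\rho(q)$ is
$\alpha$-invariant. The state $\omega^q_\rho\circ\gamma_\pm$ on $\A_0$ is
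therefore $\alpha^0$-invariant, and it is dominated by a multiple of the mixing
state $\omega_\rho$. Consequently
\begin{equation}\label{oq}
\omega_\rho^q\circ\gamma_\pm=\omega_\rho\quad\hbox{on }\A_0 .
\end{equation}

\section{Inverting the M{\o}ller morphisms}\label{inv}

All statements of this section remain true if the signs $+$ and $-$ are
exchanged and time is reversed.

\subsection{States with given incoming data}

Fix a decomposition as in Lemma \ref{split}. Let $\varphi$ be a state on $\A$
such that $\sigma=\varphi\circ\gamma_-$ is $\alpha^0$-invariant. For $A\geq0$ put
$A_t=E_{\hf\oplus\hg_-}(u_+^*\alpha_t(A)u_+)$. We claim that, as $t\to+\infty$,
\begin{equation}\label{dom}
\varphi(A)\leq4\eps\|A\|+4^{\dim\hf}\,\sigma(E_{\hg_-}A_t)+o(1).
\end{equation}
By \eqref{escape}, $\|\alpha_t(A)-u_-A_tu_-^*\|\leq4\eps\|A\|+o(1)$. By
\eqref{PP} and \eqref{inner},
$u_-A_tu_-^*\leq4^{\dim\hf}\gamma_-(E_{\hg_-}A_t)$. Applying the state
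$\varphi\circ\alpha_{-t}$, whose composition with $\gamma_-$ is again $\sigma$,
gives \eqref{dom}.

\begin{lemma}\label{unique}
Let $q$ be a channel and $\varphi$ a gauge invariant and $\alpha$-invariant
state with $\varphi(q)=1$. If $\varphi\circ\gamma_-=\omega_\rho$ or
$\varphi\circ\gamma_+=\omega_\rho$, then $\varphi=\omega_\rho^q$.
\end{lemma}

\noindent\emph{Proof.} Consider the first case. On $\A(\hf\oplus\hg_-)$ the
product states $\omega_\rho\circ E_{\hg_-}$ and $\omega_\rho$ differ only in the
density of finitely many modes, so the first is dominated by a multiple of the
second. Also $\omega_\rho(A_t)\to\omega_\rho(A)$ by \eqref{escape}. Thus
\eqref{dom} gives $\varphi(A)\leq4\eps\|A\|+C_\eps\,\omega_\rho(A)$ for all
$A\geq0$ and all $\eps>0$.

Let $A\in\G$. By the mean ergodic theorem $M_T=\frac1T\int_0^T\alpha_t(A)\,\d t$
converges for $\|\cdot\|_2$ to an invariant element $\bar A\in\M_\rho$, and
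$\bar A\in\B$ by Lemma \ref{bound}. The inequality just proved, applied to
$(M_T-\bar A)^*(M_T-\bar A)$, shows that $\varphi(A)=\varphi(M_T)$ tends to
$\varphi(\bar A)=\varphi(q\bar Aq)$. Since $q$ is minimal, $q\bar Aq=xq$ with
$x\in\C$. Hence $\varphi(A)=x=\omega^q_\rho(\bar A)=\omega^q_\rho(A)$.\fin

\subsection{Erasing the memory of the scatterer}

The central step is a unique extension property in the sense of Arveson
\cite{Arv}. Let $q$ be a simple channel and $\sigma$ a mixing state. By an
\emph{extension} we mean a completely positive map $\Phi:q\A q\to\M_\sigma$ with
$\Phi(q\gamma_-(Y))=\pi_\sigma(Y)$ for all $Y\in\A_0$. Extensions exist, because
$\A_0$ is simple and $\M_\sigma$ is hyperfinite, hence injective.

\begin{lemma}\label{key}
There is only one extension, and it is a $*$-homomorphism.
\end{lemma}

\noindent\emph{Proof.} Let $\Phi$ be an extension and $U$ an even unitary of
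$q\A q$. Put $\Delta=1-\Phi(U)^*\Phi(U)\geq0$ and
$\delta=\langle\xi,\Delta\xi\rangle$. We show that $\delta=0$.

Let $\Pi$ be a Stinespring representation of $\A$ for the map
$A\mapsto\Phi(qAq)$, on a space containing $\mathcal H_\sigma$, and let $e$ be
the projection onto $\mathcal H_\sigma$. Then $\Pi(q)e=e$. Since the compression
of $\Pi\circ\gamma_-$ to $\mathcal H_\sigma$ is the representation
$\pi_\sigma$, the algebra $\Pi(\gamma_-(\A_0))$ leaves $\mathcal H_\sigma$
invariant. Fix $\eps<1/32$ and a decomposition as in Lemma \ref{split}. Let $p$
be the first non-zero $q'_k$ in \eqref{qq}. It is a gauge invariant minimal
projection of $\A(\hf)$.

\emph{Step 1: changing the remote past.} Take $Y\in\A_0$ with $\sigma(Y^*Y)=1$
and put $\zeta_T=\pi_\sigma(\alpha^0_{-T}Y)\xi$. As $\sigma$ is mixing and
$\Delta\in\M_\sigma$,
\begin{equation}\label{leak}
\|(1-e)\Pi(U)\zeta_T\|^2=\langle\zeta_T,\Delta\zeta_T\rangle\longrightarrow\delta
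\qquad(T\to+\infty).
\end{equation}
The limit does not depend on $Y$. Let $\varphi_T$ and $\psi_T$ be the states on
$\A$ defined by the unit vectors $\zeta_T$ and $\Pi(U)\zeta_T$ in the
representation $\Pi\circ\alpha_{-T}$. Let $(\varphi,\psi)$ be a weak-$*$ limit
point of $(\varphi_T,\psi_T)$. Then $\varphi\circ\gamma_-=\sigma(Y^*\cdot\,Y)$ and
\begin{equation}\label{pair}
\varphi(q)=\psi(q)=1,\qquad\varphi\circ\gamma_+=\psi\circ\gamma_+ .
\end{equation}
The last equality holds because $\alpha_{-T}\gamma_+(Z)-\alpha^0_{-T}(Z)\to0$
for $Z\in\A_0$, and $\alpha^0_{-T}(Z)$ asymptotically commutes with the even
element $U$.

\emph{Step 2: a scatterer in a pure state has no memory.} Fix $t\in\R$, and
write $\Pi'=\Pi\circ\alpha_{t-T}$ and $P=\Pi'(p)$. We have
$\Pi(U)=\Pi'(\alpha_{T-t}U)$. By \eqref{escape}, $\alpha_{T-t}U$ lies within
$2\eps+o(1)$ of a contraction $X\in\A(\hf\oplus\hg_-)$. The projection $p$ is
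minimal in $\A(\hf)$ and commutes with the simple algebra $\A(\hg_-)$. Therefore
$pXp=X'p$ with a contraction $X'\in\A(\hg_-)$. By \eqref{inner},
$\|X'-\gamma_-(X')\|\leq2\eps$. So
\begin{equation*}
\|P\,\Pi(U)P-\Pi'(\gamma_-X')P\|\leq4\eps+o(1).
\end{equation*}
The vector $\Pi'(\gamma_-X')\zeta_T$ belongs to $\mathcal H_\sigma$. It follows that
\begin{equation*}
\|(1-e)\Pi(U)\zeta_T\|\leq\|(1-P)\Pi(U)\zeta_T\|+2\|(1-P)\zeta_T\|+4\eps+o(1).
\end{equation*}
We square this inequality and use \eqref{leak}:
\begin{equation}\label{ineq}
\delta\leq3\,\psi\big(\alpha_t(1-p)\big)+12\,\varphi\big(\alpha_t(1-p)\big)+48\eps^2
\qquad\hbox{for all }t\in\R .
\end{equation}

\emph{Step 3: sending a dilute gas.} Let $K$ be the set of all pairs of states
which satisfy \eqref{pair} and \eqref{ineq}. It is convex, weak-$*$ compact, and
invariant under time evolution and gauge transformations. Its image under
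$(\varphi,\psi)\mapsto\varphi\circ\gamma_-$ is convex and compact, and it contains
all states $\sigma(Y^*\cdot\,Y)$. As $\pi_\sigma$ is faithful, this image contains
every state of $\A_0$. For any $\rho\in(0,1)$, the pairs in $K$ with
$\varphi\circ\gamma_-=\omega_\rho$ thus form a non-empty, compact, convex and
invariant set. By the Markov--Kakutani theorem one of these pairs is fixed by
time evolution and gauge transformations.

For this pair Lemma \ref{unique} gives $\varphi=\omega_\rho^q$. Then
$\psi\circ\gamma_+=\omega_\rho$ by \eqref{pair} and \eqref{oq}. A second use of
Lemma \ref{unique}, in the other direction of time, gives $\psi=\omega^q_\rho$.
By \eqref{qq}, $\omega_\rho^q(1-p)$ differs by at most $64\eps$ from
$1-\omega_\rho(p)/\omega_\rho(q')$, and the latter tends to $0$ with $\rho$.
Hence \eqref{ineq} yields $\delta\leq960\eps+48\eps^2$. Since $\eps$ is
arbitrary, $\delta=0$.

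As $\xi$ is separating, $\Delta=0$. The same holds for $U^*$, so $U$ lies in the
multiplicative domain of $\Phi$. This domain is a $C^*$-algebra. It contains all
even unitaries, and also the odd unitaries of $q\gamma_-(\A_0)$, so it is the
whole of $q\A q$. Finally, the mean of two extensions is an extension, and thus
maps unitaries to unitaries. Since unitaries are extreme points of the unit
ball, the two extensions coincide.\fin

\subsection{Proof of Theorem \ref{AC}}

Let $\Phi$ be the extension and put
$\omega(A)=\langle\xi,\Phi(qAq)\xi\rangle$. Then $\omega(q)=1$ and
$\omega\circ\gamma_-=\sigma$. The GNS representation of $\omega$ on $q\A q$ is
$\Phi$ itself, and its range lies in $\M_\sigma$. This is the first equality of
\eqref{complete}.

To prove uniqueness, consider the unital completely positive maps
$A\mapsto\pi_\sigma\big(\alpha^0_{-t}E_{\hg_-}(u_+^*\alpha_t(A)u_+)\big)$. Let
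$\Phi':\A\to\M_\sigma$ be a pointwise weak limit point as $t\to+\infty$. For
$Y\in\A_0$ we have $\alpha_t\gamma_-(Y)-\alpha^0_t(Y)\to0$. Moreover
$\alpha^0_t(Y)$ asymptotically commutes with $u_+$ and approaches $\A(\hg_-)$.
Therefore $\Phi'\circ\gamma_-=\pi_\sigma$, and $z=\Phi'(q)$ is central in
$\M_\sigma$. On $q\A q$ the map $\Phi'+(1-z)\Phi$ is an extension, so
$\Phi'=z\Phi$ there by Lemma \ref{key}.

Now let $\varphi$ be any state with $\varphi(q)=1$ and
$\varphi\circ\gamma_-=\sigma$. Since $0\leq z\leq1$, \eqref{dom} gives
\begin{equation*}
\varphi(A)\leq4\eps\|A\|+4^{\dim\hf}\,\omega(A)\qquad\hbox{for }0\leq A\in q\A q
\hbox{ and every }\eps>0 .
\end{equation*}
Given $B\in q\A q$, Kaplansky's theorem provides a bounded sequence
$Y_j\in\A_0$ with $\pi_\sigma(Y_j)\xi\to\Phi(B)\xi$. For
$D_j=B-q\gamma_-(Y_j)$ we have $\omega(D_j^*D_j)\to0$, hence
$\varphi(D_j^*D_j)\to0$. Thus $\varphi(B)=\lim\sigma(Y_j)=\omega(B)$. This
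proves uniqueness, which in turn implies that $\omega$ is $\alpha$-invariant.

Lemma \ref{key} also gives $\Phi\circ\alpha_t=\alpha^0_t\circ\Phi$. The state
$\sigma_+=\omega\circ\gamma_+$ is then mixing, because its von Neumann algebra is
the restriction of the invariant subalgebra
$\Phi(q\gamma_+(\A_0))''\subset\M_\sigma$ to the cyclic subspace of $\xi$. We
apply the time reversed version of what has been proved to $\sigma_+$. By
uniqueness the resulting state is $\omega$, and we obtain the second equality of
\eqref{complete}.\fin

\section{Computing the time delay}\label{delay}

We prove Theorem \ref{Lev} by expressing \eqref{w} through the charge stored in
the scatterer. The bound states enter through the conserved part of this charge,
as in Mazur's bound \cite{Maz}.

\subsection{Summing over the modes}

Complete the $e_{l,k}$ by a basis of $\hd$ to a basis $(e_i)$ of $\hh$, and
write $a_i=a(e_i)$ and $N_i=a_i^*a_i$. For $A\in\G$ let
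$\partial_iA=\{a_i,[A,a_i^*]\}$. This is the coefficient of $N_i$ when $A$ is
expanded in $1,a_i,a_i^*,N_i$, and so
$(N_i|A)=\kappa\,\omega_\rho(\partial_iA)$. For a set $I$ of modes put
\begin{equation*}
|A|_I^2=\sum_{i\in I}\big(\|[a_i,A]\|^2+\|[a_i^*,A]\|^2\big),\qquad
|A|_I'=\sum_{i\in I}\|\partial_iA\|,\qquad
\|A\|_I=\|A\|+|A|_I+|A|_I' .
\end{equation*}
We write $\tn A$ for $\|A\|_I$ when $I$ contains all modes. These norms are
$*$-invariant and lower semicontinuous, and submultiplicative by Leibniz' rule.
Suppose $\tn A<\infty$. If we change the density one mode at a time and use
dominated convergence, we find
\begin{equation}\label{deriv}
\sum_i(N_i|A)=\kappa\,\partial_\rho\omega_\rho(A).
\end{equation}

Let $P$ project onto the modes in $I$. The anticommutation relations and the
Cauchy--Schwarz inequality give $|V_t|_I+|V_t|'_I\leq C\eta_P(t)$. Duhamel's
formula gives $|\Gamma_t|_I\leq\int|V_s|_I$ and
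$|\Gamma_t|'_I\leq\int|V_s|'_I+(\int|V_s|_I)^2$, with integrals over the interval
between $0$ and $t$. Thus $\|\Gamma_t\|_I$ is bounded in four cases: for
$t\leq0$ if $I=\{l\geq0\}$, for $t\geq0$ if $I=\{l\leq0\}$, for all $t$ if
$I=\{l=0\}$, and for $|t|\leq1$ if $I$ is arbitrary. Since
$(\gamma_\pm N_i|A)=\lim(N_i|\Gamma_t^*A\Gamma_t)$, Fatou's lemma yields
\begin{align}
\sum_{l\geq0}\sum_k|(\gamma_-N_{l,k}|A)|+\sum_{l<0}\sum_k|(\gamma_+N_{l,k}|A)|
&\leq C\tn A,\label{b1}\\
\sum_k|(\gamma_\pm N_{l,k}|A)|\leq C\|\alpha_{-l}A\|_{\{l=0\}}
&\leq C'\tn A\qquad\hbox{uniformly in }l .\label{b2}
\end{align}
We put $J^\pm_l(A)=\sum_k(\gamma_\pm N_{l,k}|A)$, so that
$J^\pm_l(\alpha_mA)=J^\pm_{l-m}(A)$.

\subsection{The stored charge}

For a projection $P$ on $\hh$ let $N_P$ be the corresponding number operator,
and put $X_P(t)=\Gamma_t\,i[V_t,N_P]\,\Gamma_t^*$. The commutator is a sum of
monomials in which one form factor is multiplied by $P$. Hence
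$\|X_P(t)\|\leq\eta_P(t)$, the map $P\mapsto X_P(t)$ is additive and continuous
from the strong to the norm topology, and $X_1=0$. For $P$ of finite rank,
$X_P(t)$ is the derivative of $\alpha_t\alpha^0_{-t}(N_P)$. With $N_\hd$ the number
operator of the dot, define
\begin{equation*}
Q_l=N_\hd+\int_{-\infty}^0X_{1_{s>l}}(t)\,\d t-\int_0^\infty X_{1_{s<l}}(t)\,\d t,
\qquad Q=Q_0 .
\end{equation*}
Approximation by projections of finite rank gives the norm convergent series
\begin{equation}\label{Q}
Q=N_\hd+\sum_{l\geq0,\,k}(N_{l,k}-\gamma_-N_{l,k})+\sum_{l<0,\,k}(N_{l,k}-\gamma_+N_{l,k}),
\qquad
Q_l-Q_{l+1}=\sum_k(\gamma_+N_{l,k}-\gamma_-N_{l,k}).
\end{equation}
So $Q$ counts the particles which have arrived and have not yet left. We have
$\alpha_l(X_P(t))=X_{P'}(t+l)$, where $P'$ is the translate of $P$ by $l$.
Therefore $\alpha_l(Q)=Q_l+\int_0^lX_1=Q_l$. From \eqref{deriv} and \eqref{Q} we
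obtain, first for $L=0$ and then by induction for all $L\in\Z$,
\begin{equation}\label{cons}
F_L(A):=\sum_{l\geq-L}J_l^-(A)
=\kappa\,\partial_\rho\omega_\rho(A)-(Q_{-L}|A)-\sum_{l<-L}J^+_l(A)
\qquad\hbox{if }\tn A<\infty .
\end{equation}
By \eqref{b1}, used on the left for $L\leq0$ and on the right for $L>0$, we have
$|F_L(A)|\leq C\tn A$. Moreover $F_L(A)\to0$ as $L\to-\infty$. As
$L\to+\infty$, it converges in Ces\`aro mean to
$\kappa\,\partial_\rho\omega_\rho(A)-(\bar Q|A)$, where $\bar Q\in\M_\rho$ is the
ergodic mean of the $Q_l$.

Let us compute $\bar Q$. By Lemma \ref{bound} it belongs to the finite
dimensional algebra $\B_1$ of $\alpha_1$-invariant elements of $\G$. Let
$B\in\B_1$. Then $B=\Gamma_m\alpha^0_m(B)\Gamma_m^*$ for $m\in\Z$. As
$m\to-\infty$, the distance between $\alpha^0_m(B)$ and its conditional
expectation onto the modes outside $I=\{l\geq0\}$ tends to zero. Lower
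semicontinuity gives $\|B\|_I<\infty$. The modes with $l<0$ are treated likewise,
so $\tn B<\infty$. Next, $(\gamma_\pm N_{l,k}|B)$ does not depend on $l$, and so
it vanishes by Bessel's inequality. Thus \eqref{cons} reduces to
\begin{equation*}
(\bar Q|B)=(Q|B)=\kappa\,\partial_\rho\omega_\rho(B).
\end{equation*}
The right hand side is unchanged if $B$ is replaced by $\alpha_t(B)\in\B_1$.
Hence $\bar Q\in\B$. Choosing the channels so that they diagonalize $\bar Q$, we get
\begin{equation}\label{fisher}
(\bar Q|Q)=(\bar Q|\bar Q)=\sum_q\frac{(\bar Q|q)^2}{\omega_\rho(q)}
=\kappa^2\sum_q\frac{p_q'(\rho)^2}{p_q(\rho)}\ .
\end{equation}

\subsection{Proof of Theorem \ref{Lev}}

We cut the integrals which define $Q$ into unit intervals and write
$Q=\sum_{j\in\Z}\alpha_j(R_j)$, with $N_\hd$ included in $R_0$. Apart from this
term, $R_j$ is an integral over $\theta\in[0,1]$ of elements
$\pm\Gamma_\theta\,\alpha^0_{-j}(i[V_{j+\theta},N_P])\,\Gamma_\theta^*$. Here
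$P=1_{s>0}$ for $j<0$ and $P=1_{s<0}$ for $j\geq0$. These elements satisfy
$\tn{\cdot}\leq C\eta_P(j+\theta)$, so $\sum_j\tn{R_j}<\infty$. They have
expectation zero, since $\omega_\rho$ is invariant under the flow generated by
$N_P$. Hence $\omega_\rho(R_j)=n\rho\,\delta_{j0}$ for all $\rho$.

Put $G(L)=\sum_jF_{L+j}(R_j)$. By dominated convergence $G$ is bounded and tends
to $0$ at $-\infty$, while at $+\infty$ it has the Ces\`aro limit
$\bar G=\kappa n-(\bar Q|Q)$. By \eqref{b2} the series $J_l^-(Q)$ converges
absolutely, and $G(L)-G(L-1)=J^-_{-L}(Q)$.

For $m\neq0$ we have $(\gamma_-N_{m,k'}|\gamma_-N_{0,k})=0$. By \eqref{Q} the
inner sum in \eqref{w} therefore converges to $(Q_m-Q_{m+1}|\gamma_-N_{0,k})$, and
\begin{equation*}
\kappa\,c(m)=J^-_{-m}(Q)-J^-_{-m-1}(Q)=2G(m)-G(m-1)-G(m+1).
\end{equation*}
Summation by parts gives
\begin{equation*}
\kappa\sum_{m\neq0}m\,r^{|m|}c(m)
=\sum_{m\geq1}\big[(1-r^2)-m(1-r)^2\big]r^{m-1}\big(G(m)-G(-m)\big).
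\end{equation*}
The means with weights $(1-r)r^{m-1}$ and $m(1-r)^2r^{m-1}$ both reproduce
Ces\`aro limits as $r\uparrow1$. The right hand side thus tends to
$2\bar G-\bar G=\bar G$. Together with \eqref{fisher} this proves
\eqref{levinson}.\fin

\section{Strongly coupled systems}\label{ex}

We now determine $\B$ in three situations. Twice we use Wiener's theorem: if an
integrable function has a Fourier transform without zeros, then convolution with
it is injective on bounded continuous functions. Note that
$t\mapsto\langle f,f_t\rangle$ is integrable for regular $f\in\hh_0$, and that
$\hat f$ is continuous.

\subsection{Quantum dots}

Take $n=2$, with annihilation operators $d_1,d_2$ and occupations $n_1,n_2$.
Let $f_1,f_2\in\hh_0$ be regular vectors with values in orthogonal subspaces of
$\hk$, whose Fourier transforms have no zeros. Consider
\begin{equation*}
V=x(n_1+n_2)+y\,n_1n_2+\sum_{j=1,2}\big(a^*(f_j)D_j+D_j^*a(f_j)\big),\qquad x,y\in\R,
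\end{equation*}
with $D_j$ as in the table below. For regular $g\in\hh_0$,
\begin{equation*}
\gamma_\pm(a(g))=a(g)-i\sum_j\int_0^{\pm\infty}\langle g,(f_j)_t\rangle\,\alpha_t(D_j)\,\d t .
\end{equation*}
An element $B\in\B$ commutes with the difference of these two expressions. If $g$
runs through the translates of $f_j$, Wiener's theorem gives $[B,D_j]=0$. The same
formula then shows that $B$ commutes with every $a(g)$. So $\B$ consists of the
elements of $\G\cap\A(\hd)$ which commute with the $D_j$ and $D_j^*$. The
resulting channels and time delays are as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
model & $D_j$ & classes $p_q$ & $w(\rho)$\\
\hline\hline
Anderson & $d_j$ & $1$ & $2$\\ \hline
infinite repulsion & $(1-n_{3-j})d_j$ & $1-\rho^2,\ \rho^2$ &
$2(1-\rho)/(1+\rho)$\\ \hline
decoupled & $0$ & $(1-\rho)^2,\ \rho(1-\rho),\ \rho(1-\rho),\ \rho^2$ & $0$\\
\hline
\end{tabular}
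\end{center}
All these channels are simple, hence complete. In the second line the total time
delay is in general not an integer, but it is still independent of all
parameters of the model.

\subsection{Repulsive interactions}

Take $n=0$. Let $f_1,\dots,f_J$ be regular, and suppose that the vectors
$\hat f_j(\lambda)\in\hk$ vanish for $\lambda<0$ and are linearly independent for
each $\lambda>0$. Let $V=\sum_kV^{(k)}$, where $V^{(k)}\geq0$ is a normal ordered
$k$-body polynomial in the $a^*(f_j)$ and $a(f_j)$. An example is
$V=\sum y_{ij}\,a^*(f_i)a^*(f_j)a(f_j)a(f_i)$ with arbitrary $y_{ij}\geq0$, for a
gas with kinetic energy $-\Delta$. The $f_j$ may be distinct translates of a
Gaussian in $\R^d$ with $d\geq5$, or of the Laplacian of a Gaussian in $\R^3$. We
claim that the gas is asymptotically complete.

Otherwise there is a channel $q$ which annihilates the Fock vacuum. It commutes
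with the Fock space Hamiltonian $H=\d\Gamma(h)+V$. By \eqref{qq} the part of its
range with the fewest particles is finite dimensional. So $H\Psi=E\Psi$ for some
$\Psi\neq0$ with a fixed positive number of particles. Write
$[a(g),V]=\sum_j\langle g,f_j\rangle K_j$, and let $\Psi(\lambda)$ be obtained
from $\Psi$ by annihilating a particle of energy $\lambda$. Then
$\int\|\Psi(\lambda)\|^2\d\lambda<\infty$ and, for almost all $\lambda$,
\begin{equation*}
(\lambda+H-E)\Psi(\lambda)=-\sum_j\hat f_j(\lambda)\otimes K_j\Psi .
\end{equation*}
The operator on the left is injective except for countably many $\lambda$, so
$\Psi(\lambda)=0$ for almost all $\lambda<0$. Let $\mu_j$ be the spectral measure
of $H-E$ for the vector $K_j\Psi$. By linear independence,
$\|\Psi(\lambda)\|^2\geq C\int(\lambda+x)^{-2}\d\mu_j(x)$, with $C>0$ uniform on
compact subsets of $(0,\infty)$. Integration over $\lambda$ forces
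$\mu_j((-\infty,0))=0$. Hence $\Psi(\lambda)$ lies in the spectral subspace
$H\geq E$, and
\begin{equation*}
\int_0^\infty\!\lambda\|\Psi(\lambda)\|^2\d\lambda
\leq\int\langle\Psi(\lambda),(\lambda+H-E)\Psi(\lambda)\rangle\,\d\lambda
=-\sum_j\langle\Psi,a^*(f_j)K_j\Psi\rangle
=-\sum_kk\langle\Psi,V^{(k)}\Psi\rangle\leq0 .
\end{equation*}
This contradicts $\Psi\neq0$.

\subsection{Generic interactions}

We prove Theorem \ref{gen}, writing $\B(V)$ for the algebra associated with $V$.
Suppose that $V_m\to V$ in $\mathcal V$ and that $q_m\in\B(V_m)$ are projections
different from $0$ and $1$. The proof of Lemma \ref{split} shows that, for given
$\eps$, one decomposition serves for all large $m$. By Lemma \ref{bound} the
sequence $(q_m)$ is then relatively compact in norm. Its limit points are
projections of $\B(V)$ different from $0$ and $1$. In view of \eqref{equiv},
completeness is an open condition.

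For density we may assume that the $\hh_0$-components of the form factors of $V$
take values in a finite dimensional subspace $\hk_0\subset\hk$. Such $V$ are dense
by dominated convergence. Let $\hh_1$ be the sum of $\hd$ and the space of
$\hk_0$-valued functions with energy in $\Sigma$. On $\A(\hh_1^\perp)$ the
morphism $\gamma_-$ is the identity, so $\B(V)\subset\A(\hh_1)$.

Write $N(g)=a^*(g)a(g)$. If $B\in\A(\hh_1)$ commutes with $N(g)$ for all regular
$g\in\hh_1$, it is fixed by all unitaries of $\hh_1$ which differ from $1$ by an
operator of finite rank. These can move any finite dimensional subspace to an
orthogonal one, so $B$ is a scalar. Since $\dim\B(V)<\infty$, there are finitely
many regular $g_l\in\hh_1$ such that only the scalars of $\B(V)$ commute with all
$N(g_l)$.

Choose a regular scalar function $\chi$ whose Fourier transform is supported in
$\Sigma$ and is non-zero almost everywhere there. Let $\chi^l$ be the products of
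$\chi$ with orthonormal vectors of $\hk_0^\perp$, and put
$W=\sum_lN(g_l)N(\chi^l)\in\mathcal V$. We claim that $\B(V+yW)=\C$ for all small
$y\neq0$. If not, there are $y_m\to0$, $y_m\neq0$, and projections
$q_m\in\B(V+y_mW)$ which converge to a non-trivial projection $q\in\B(V)$. Denote
the objects associated with $V+y_mW$ by a superscript $m$. Then $q_m$ commutes with
\begin{equation*}
\frac{1}{iy_m}(\gamma^m_+-\gamma^m_-)\big(a^*(\chi^l_s)\big)
=\int_\R\langle\chi_t,\chi_s\rangle\,\alpha^m_t\big(N(g_l)a^*(\chi^l)\big)\,\d t .
\end{equation*}
By dominated convergence,
$\int\langle\chi_t,\chi_s\rangle\,\alpha_t([q,N(g_l)])\,a^*(\chi_t^l)\,\d t=0$.
The anticommutator with $a(\chi^l_s)$ gives
\begin{equation*}
\int_\R|\langle\chi,\chi_{s-t}\rangle|^2\,\alpha_t\big([q,N(g_l)]\big)\,\d t=0
\qquad\hbox{for all }s\in\R .
\end{equation*}
The Fourier transform of this kernel is proportional to the autocorrelation of
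$|\hat\chi|^2$, which is positive everywhere. By Wiener's theorem $q$ commutes
with all $N(g_l)$, a contradiction.\fin

\section{Conclusion}

Asymptotic completeness of a locally interacting Fermi gas does not require weak
coupling. It holds exactly when there is no bound state, which is the generic
case, and the total time delay decides whether this is so. The integer in
Levinson's theorem is replaced by a rational function of the density, determined
by the classes of the channels in $K_0(\G)$.

Three cases are not covered. For channels which are not simple we have proved
\eqref{levinson} but not \eqref{complete}. States at zero temperature are not
mixing in our sense. Finally, regularity is stronger than the integrable decay
which suffices at weak coupling. It excludes general form factors for $-\Delta$
in dimension $d\leq4$, and with them the half-bound states of \cite{KR}, whose
contribution in an interacting gas remains to be found.

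\begin{thebibliography}{99}

\bibitem{KR} J. Kellendonk and S. Richard, \emph{The topological meaning of
Levinson's theorem, half-bound states included}, J. Phys. A {\bf 41}, 295207 (2008).

\bibitem{R} S. Richard, \emph{Levinson's theorem: an index theorem in scattering
theory}, Oper. Theory Adv. Appl. {\bf 254}, 149 (2016).

\bibitem{ACLR} A. Alexander, A. Carey, G. Levitina and A. Rennie, \emph{Analytic
spectral flow formula for unitaries and Levinson's theorem}, arXiv:2604.22451.

\bibitem{Rob} D. W. Robinson, \emph{Return to equilibrium}, Commun. Math. Phys.
{\bf 31}, 171 (1973).

\bibitem{Maa} H. Maassen, \emph{On the invertibility of M{\o}ller morphisms},
J. Math. Phys. {\bf 23}, 1848 (1982).

\bibitem{BM} D. D. Botvich and V. A. Malyshev, \emph{Unitary equivalence of
temperature dynamics for ideal and locally perturbed Fermi-gas}, Commun. Math.
Phys. {\bf 91}, 301 (1983).

\bibitem{FMU} J. Fr\"ohlich, M. Merkli and D. Ueltschi, \emph{Dissipative
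transport: thermal contacts and tunnelling junctions}, Ann. Henri Poincar\'e
{\bf 4}, 897 (2003).

\bibitem{JOP} V. Jak\v si\'c, Y. Ogata and C.-A. Pillet, \emph{The Green--Kubo
formula for locally interacting fermionic open systems}, Ann. Henri Poincar\'e
{\bf 8}, 1013 (2007).

\bibitem{CMP} H. D. Cornean, V. Moldoveanu and C.-A. Pillet, \emph{On the steady
state correlation functions of open interacting systems}, Commun. Math. Phys.
{\bf 331}, 261 (2014).

\bibitem{MB} H. Maassen and D. Botvich, \emph{A Galton--Watson estimate for Dyson
series}, arXiv:2607.03235.

\bibitem{Enss} V. Enss, \emph{Asymptotic completeness for quantum mechanical
potential scattering I}, Commun. Math. Phys. {\bf 61}, 285 (1978).

\bibitem{KM} B. K\"ummerer and H. Maassen, \emph{A scattering theory for Markov
chains}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. {\bf 3}, 161 (2000).

\bibitem{GHK} R. Gohm, F. Haag and B. K\"ummerer, \emph{Universal preparability of
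states and asymptotic completeness}, arXiv:1605.00315.

\bibitem{AJPP} W. Aschbacher, V. Jak\v si\'c, Y. Pautrat and C.-A. Pillet,
\emph{Topics in non-equilibrium quantum statistical mechanics}, Lecture Notes in
Math. {\bf 1882}, 1 (2006).

\bibitem{Ren} J. Renault, \emph{A groupoid approach to $C^*$-algebras}, Lecture
Notes in Math. {\bf 793} (Springer, 1980), Appendix.

\bibitem{ZL} C. Zhang and M. Levin, \emph{Classification of interacting Floquet
phases with $U(1)$ symmetry in two dimensions}, arXiv:2010.02253;
\emph{Bulk-boundary correspondence for interacting Floquet systems in two
dimensions}, arXiv:2209.03975.

\bibitem{AM} H. Araki and H. Moriya, \emph{Equilibrium statistical mechanics of
fermion lattice systems}, Rev. Math. Phys. {\bf 15}, 93 (2003).

\bibitem{Arv} W. Arveson, \emph{Subalgebras of $C^*$-algebras}, Acta Math.
{\bf 123}, 141 (1969).

\bibitem{Maz} P. Mazur, \emph{Non-ergodicity of phase functions in certain
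systems}, Physica {\bf 43}, 533 (1969).

\end{thebibliography}

\end{document}
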